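\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[theo]{\bf Remark}

\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\T}{\mathscr{T}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title[Arithmeticity and strong rigidity]{Arithmetic varieties of dimension at least two have strongly rigid finite covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective variety of dimension at least two, defined over a number field. Using Kodaira fibrations, we construct a smooth finite cover of $X$ which is determined, up to complex conjugation, by its homotopy type. For varieties of general type the existence of such a cover is equivalent to being defined over a number field.
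\end{abstract}
\maketitle

\section{Introduction and statement of results}

A complex projective variety is called {\it arithmetic} if it can be defined over $\Qb$. A compact K\"ahler manifold $Y$ is {\it strongly rigid} if every compact K\"ahler manifold homotopy equivalent to $Y$ is biholomorphic to $Y$ or to its complex conjugate $\overline{Y}$. By a {\it finite cover} we mean a finite surjective morphism, possibly ramified. Varieties and manifolds are connected unless otherwise stated.

Belyi's theorem \cite{Belyi} says that the arithmetic curves are the covers of $\PP^1$ branched over three points. Each of them can therefore be specified by topological data alone. Several criteria for arithmeticity have been found in higher dimension. Paranjape's \cite{Paranjape} is in terms of rigid branch divisors, and those of Gonz\'alez-Diez \cite{GD2} for surfaces and of Javanpeykar \cite{Javanpeykar} for complete intersections are in terms of Lefschetz pencils. Gonz\'alez-Diez and Reyes-Carocca \cite{GR1} asked how much of arithmeticity is visible in uniformization. They considered {\it Kodaira fibrations}, the compact surfaces which carry a non-isotrivial holomorphic submersion onto a curve, and showed that their arithmeticity is decided both by the base curve and by the universal cover. In \cite{GR2} they treated other surfaces by uniformizing Zariski open subsets.

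A strongly rigid projective manifold is arithmetic, and it is specified by topology in the strictest sense. The classical examples are special varieties: compact ball quotients of dimension at least two and other locally symmetric spaces, by the theorem of Siu \cite{Siu}, some quotients of products of curves \cite{Catanese} and some Kodaira fibrations \cite{CR}. See \cite{BC} for an account. We show that strong rigidity accounts for the arithmeticity of every variety of general type other than a curve.

\begin{theo}\label{criterion}
A smooth projective variety $X$ of general type and of dimension at least two is arithmetic if and only if there is a finite cover $Y\to X$ with $Y$ a strongly rigid manifold.
\end{theo}

The substance of this statement is the existence of $Y$. It holds in every Kodaira dimension, and with a stronger form of rigidity.

\begin{theo}\label{cover}
Every smooth arithmetic projective variety $X$ of dimension $n\ge 2$ has a smooth finite cover $Y\to X$ with the following properties.
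\begin{itemize}
\item[(a)] Let $M$ be a compact K\"ahler manifold and $h:M\to Y$ a continuous map such that $h^*\ne0$ on $H^{2n}(Y,\RR)$. Then there is a holomorphic or antiholomorphic surjection $g:M\to Y$ such that $g^*=h^*$ on $H^{2n}(Y,\RR)$.
\item[(b)] $Y$ is strongly rigid.
\end{itemize}
\end{theo}

No blow-up of $X$ is made, no divisor is removed, and the homotopy equivalences in (b) are not required to respect any additional structure. The manifold $Y$ will be a subvariety of a product of Kodaira fibrations. The proof rests on the following result, which describes a cover of an arbitrary variety by differential equations on a power of a single curve.

\begin{theo}\label{abel}
Let $X$ be a smooth projective variety of dimension $n\ge2$ defined over an algebraically closed field $k\subset\CC$. There exist, over $k$, a smooth projective curve $C$ of genus at least two, a subspace $U\subset H^0(C,K_C)$, an integer $d$ and a smooth connected subvariety $V\subset C^d$ such that:
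\begin{itemize}
\item[(a)] $V$ is a finite cover of $X$ and is invariant under permutations of the coordinates.
\item[(b)] If $q_1,\dots,q_d$ are pairwise distinct non-constant holomorphic maps from a complex manifold $M$ to $C$, then $(q_1,\dots,q_d)$ takes its values in $V$ if and only if
\begin{equation}\label{relation}
q_1^*\omega+\dots+q_d^*\omega=0\qquad\text{for all }\omega\in U.
\end{equation}
\end{itemize}
\end{theo}

When $M$ is compact K\"ahler, condition \eqref{relation} depends only on the homotopy classes of the $q_i$. What remains is to force these classes to contain holomorphic maps to the given curve $C$. For this we construct rigid Kodaira fibrations in Section \ref{s2}. After proving Theorem \ref{abel} in Section \ref{s3}, we use Belyi maps in Section \ref{s4} to attach these fibrations to $V$ without creating singularities.

We do not claim that $Y$ is aspherical or that it is Galois over $X$. Nor do we settle whether all arithmetic varieties come from finite covers of moduli spaces of curves, as asked in \cite{BH} and \cite{Braungardt}.

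\section{Rigidity of Kodaira surfaces}\label{s2}

The surfaces of this section are obtained by Kodaira's method \cite{Kodaira}. Curves with a triangle group action were used for similar purposes in \cite{CR} and \cite{GD3}, and the study of Kodaira fibrations by harmonic maps goes back to Jost and Yau \cite{JY}.

Fix $m\ge6$ and let $Q_m$ be the Fermat curve $u^m+v^m=1$. The function $u^m$ makes it a Galois cover of $\PP^1$ with group $(\ZZ/m)^2$, ramified with index $m$ over $0,1,\infty$. An element $(a,b)$ has a fixed point only if $a=0$, $b=0$ or $a=b$. Hence the elements $(0,0)$, $(1,2)$ and $(2,5)$, which generate the group, have pairwise disjoint graphs. Let $R_m\subset Q_m\times Q_m$ be the union of these graphs.

Let $B\to Q_m$ be the unramified cover with group $H_1(Q_m,\ZZ/2)$. It is characteristic, so $B\to\PP^1$ is Galois, say with group $G$. The preimage of $R_m$ in $B\times B$ is the disjoint union of the graphs of the elements of a set $\mathcal{G}\subset G$ which contains $1$ and generates $G$. Pull-back from $Q_m$ to $B$ kills $H^1$ and $H^2$ with coefficients in $\ZZ/2$. By the K\"unneth formula the class of this preimage is even, so it is the branch curve of a double cover $S_m'\to B\times B$. The first projection
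\[
f:S_m'\to B
\]
is a Kodaira fibration. Its fibre over $b$ is a double cover of $B$ branched at the points $\gamma(b)$, $\gamma\in\mathcal{G}$.

Let $S_m\to Q_m\times Q_m$ be the Galois closure of $S_m'\to Q_m\times Q_m$. The latter map is unramified outside $R_m$ and has index two along every curve over $R_m$. Thus $S_m\to S_m'$ is unramified and $S_m$ is smooth. All these covers are defined over $\Qb$.

We shall use the following result from \cite[\S1]{DM}.

\medskip
{\bf Theorem (Daskalopoulos--Mese)}
Let $M$ be a compact K\"ahler manifold, $\T$ the Teichm\"uller space of a surface of finite type, and $\rho$ a homomorphism from $\pi_1(M)$ to its mapping class group whose image contains two independent pseudo-Anosov elements. Then there is a $\rho$-equivariant map $\widetilde M\to\T$ which is harmonic for the Weil--Petersson metric. If its real rank is at least three at some point, it is holomorphic or antiholomorphic.

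\medskip
We also need a uniqueness principle: {\it two non-constant holomorphic maps $\widetilde M\to\T$ which are equivariant for the same homomorphism are equal.} Indeed, they are harmonic of rank at least two, and the Weil--Petersson metric is negatively curved and geodesically convex \cite{Wolpert}, so Hartman's argument \cite{Hartman} applies. For the same reason, homotopic non-constant holomorphic maps from $M$ to a curve of genus at least two are equal.

\begin{prop}\label{siu}
Let $S$ be a connected finite unramified cover of $S_m'$ and $M$ a compact K\"ahler manifold. Every continuous map $h:M\to S$ with $h^*\neq0$ on $H^4(S,\RR)$ is homotopic to a holomorphic or antiholomorphic map.
\end{prop}

\begin{proof}
Homotopies lift, so we may take $S=S_m'$. Let $F$ be a fibre of $f$, let $\T(F)$ and $\T(F,*)$ be its Teichm\"uller spaces without and with a marked point, and let $c:\HH=\widetilde B\to\T(F)$ be the classifying map. By Bers \cite{Bers}, the fibre of $\T(F,*)\to\T(F)$ over a Riemann surface is the universal cover of that surface, and the point-pushing group acts on it as the covering group. Consequently
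\begin{equation}\label{bersspace}
\widetilde S=\HH\times_{\T(F)}\T(F,*),
\end{equation}
where $\pi_1(S)$ acts on $\T(F,*)$ by mapping classes. Let $\rho$ be the resulting action of $\pi_1(M)$.

The image of $h_*$ has finite index in $\pi_1(S)$, since otherwise $h$ would factor through a non-compact $4$-manifold. Thus the image of $\rho$ contains a finite index subgroup of the point-pushing group. By Kra's theorem \cite{Kra} it contains two independent pseudo-Anosov elements, given by powers of two non-commuting filling loops.

The Weil--Petersson form induces on $S$ a closed semipositive form which is positive on a dense open set. Its class $\theta$ satisfies $\theta^2\ne0$. Since $\T(F,*)$ is contractible, the pull-back of the Weil--Petersson form by any smooth $\rho$-equivariant map represents $h^*\theta$. As $h^*\theta^2\neq 0$, such a map has rank at least four somewhere. After replacing $M$ by $\overline M$ if necessary, we therefore have a $\rho$-equivariant holomorphic map $\varphi:\widetilde M\to\T(F,*)$ whose projection $\psi:\widetilde M\to\T(F)$ is not constant.

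The involution $\iota$ of the double cover $F\to B$ commutes with the monodromy of $f$, so $\iota\circ\psi=\psi$ by uniqueness. The fixed locus of $\iota$ is the Teichm\"uller space of $B$ with marked points indexed by $\mathcal G$. Forgetting these points gives a holomorphic map $\widetilde M\to\T(B)$ which is invariant under $\pi_1(M)$, and hence constant. Its value is a complex structure $B'$ on the surface $B$. Forgetting all the points but one gives, for each $\gamma\in\mathcal G$, a holomorphic map
\[
g_\gamma:M\to B'\quad\text{homotopic to}\quad\gamma\circ f\circ h .
\]
These maps are surjective, because their images in $\pi_1(B)$ have finite index.

We claim that $B'=B$ in $\T(B)$. On $H^1(B,\ZZ)$ we have $g_\gamma^*=g_1^*\gamma^*$, and $g_1^*$ is injective. Hence $\gamma^*$ respects the Hodge decomposition of $B'$, and $\gamma_*$ is an automorphism of its Jacobian. If $j$ is an Abel--Jacobi embedding of $B'$, the maps $j\circ g_\gamma$ and $\gamma_*\circ j\circ g_1$ differ by a constant. It follows that $g_\gamma=\gamma'\circ g_1$ for an automorphism $\gamma'$ of $B'$. Up to conjugation, $\gamma$ and $\gamma'$ agree on a finite index subgroup of $\pi_1(B)$. Roots are unique in $\pi_1(B)$, so $\gamma$ and $\gamma'$ are homotopic. Thus $B'$ is a fixed point of $G$ in $\T(B)$. The fixed locus of $G$ is the Teichm\"uller space of a sphere with three marked points. It consists of the single point $B$, which proves the claim.

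Now $g_1:M\to B$ is holomorphic and homotopic to $f\circ h$. Let $\widetilde g_1:\widetilde M\to\HH$ be the lift which is equivariant for $f_*h_*$. Uniqueness gives $c\circ\widetilde g_1=\psi$. By \eqref{bersspace}, the pair $(\widetilde g_1,\varphi)$ is an $h_*$-equivariant holomorphic map $\widetilde M\to\widetilde S$. It descends to a map $M\to S$, which is homotopic to $h$ because $S$ is aspherical.
\end{proof}

\section{Subvarieties of powers of a curve}\label{s3}

In this section we prove Theorem \ref{abel}. Each general choice below is made in a non-empty Zariski open set, and so can be made over $k$.

\subsection{The variety as a family of divisors}\label{divisors}
Embed $X$ in $\PP^N$ and let $C_0$ be a curve of genus two. The hyperelliptic map induces a Galois cover $C_0^N\to\mathrm{Sym}^N\PP^1=\PP^N$. By Kleiman's theorem \cite{Kleiman}, the preimage of a general projective translate of $X$ is smooth. Any of its components is a finite cover of $X$ contained in a power of the Jacobian of $C_0$. We may therefore assume that $X$ is a subvariety of an abelian variety $A$.

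Let $\widehat A$ be the dual of $A$, and write $\mathcal P_a$ for the line bundle on $\widehat A$ which corresponds to $a\in A$. Choose a line bundle $\mathcal M$ on $X$ such that, for all $\xi\in\widehat A$, the bundle $\mathcal M\otimes\xi$ is very ample, has no higher cohomology and has at least $n+2$ independent sections. The Fourier--Mukai transform of $\mathcal M$ is then a vector bundle $\mathcal E$ on $\widehat A$ with fibres $H^0(X,\mathcal M\otimes\xi)$. Let $P\to\widehat A$ be the bundle of lines in $\mathcal E$. We put $\nu=\dim P$ and $L_a=\OO_P(1)\otimes\mathcal P_a$.

The Fourier--Mukai transform is an equivalence of derived categories which sends the skyscraper sheaf $\CC_a$ to $\mathcal P_a$ \cite{Mukai}. Hence
\begin{equation}\label{mukai}
H^0(P,L_a)=\Hom(\mathcal E,\mathcal P_a)=\Hom(\mathcal M,\CC_a)\cong
\begin{cases}\CC&\text{if }a\in X,\\ 0&\text{if }a\notin X.\end{cases}
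\end{equation}
For $x\in X$ the only member of $|L_x|$ is the smooth divisor
\[
H_x=\{[s]\in P: s(x)=0\}.
\]

We want a curve in $P$ whose tangencies with the divisors $H_x$ are generic. Call a {\it contact of type} $(m_1,\dots,m_r)$, where $r\geq1$ and all $m_i\ge2$, a pair $(x,\zeta)$ in which $x\in X$ and $\zeta\subset H_x$ is a disjoint union of subschemes isomorphic to $\operatorname{Spec}\CC[z]/(z^{m_i})$. Put $\ell=\sum m_i$ and $\kappa=\ell-r$. Let $\zeta^-\subset\zeta$ be obtained by lowering each length by one. Differentiating $s(x)$ with respect to $x$ gives a linear map
\begin{equation}\label{derivative}
T_xX\longrightarrow H^0(\zeta^-,L_x)\cong\CC^\kappa .
\end{equation}
We say that the contact is {\it bad} if $\kappa\le n+1$ and \eqref{derivative} is not surjective. Bad contacts have $\ell\le2n+2$, so they belong to finitely many types.

\begin{lemm}\label{count}
The bad contacts of a given type form a family of dimension less than $\ell(\nu-1)$.
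\end{lemm}

\begin{proof}
Fix $x$. On the smooth $(\nu-1)$-fold $H_x$, the subschemes isomorphic to $\operatorname{Spec}\CC[z]/(z^m)$ depend on $m(\nu-1)-(m-1)$ parameters. Thus $\zeta$ depends on $\ell(\nu-1)-\kappa$ parameters.

By very ampleness, $s(x)$ and the components $u_1,\dots,u_n$ of the derivative of $s$ at $x$ are, locally on $\widehat A$, independent linear forms on $\mathcal E$. Near a given point of $H_x$ we normalize $s$ by an equation $\lambda(s)=1$, where the linear form $\lambda$ is independent of these $n+1$ forms. Then $u_1,\dots,u_n$ are part of a coordinate system on $H_x$.

Parametrize the components of $\zeta$. The map \eqref{derivative} is the $\kappa\times n$ matrix of the Taylor coefficients of $u_1,\dots,u_n$, taken up to order $m_i-2$ on the $i$-th component. Its entries are independent coordinates on the space of parametrized jets. The locus where its rank is less than $\kappa$ thus has codimension $n-\kappa+1$. Letting $x$ vary, we find that the bad contacts depend on at most
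\[
n+\ell(\nu-1)-\kappa-(n-\kappa+1)=\ell(\nu-1)-1
\]
parameters.
\end{proof}

\subsection{The choice of the curve}
Let $\Sigma\subset P$ be the smooth surface cut out by $\nu-2$ general members of a sufficiently high multiple of an ample linear system. The Koszul complex and Kodaira vanishing give $H^0(\Sigma,L_a)=H^0(P,L_a)$ for all $a\in A$. By the Lefschetz theorem, $H_1(\Sigma,\ZZ)=H_1(\widehat A,\ZZ)$. Hence $\Pic^0(\Sigma)=A$, and every numerically trivial line bundle on $\Sigma$ belongs to $A$. Writing $L=L_0|_\Sigma$, we deduce from \eqref{mukai}:
\begin{itemize}
\item[$(*)$] The effective divisors on $\Sigma$ numerically equivalent to $L$ are exactly the divisors $H_x\cap\Sigma$ with $x\in X$.
\end{itemize}
These divisors cover $\Sigma$, because every section of $\mathcal M\otimes\xi$ has a zero. In particular they are non-zero.

We next choose an ample divisor $H$ on $\Sigma$ with the following property:
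\begin{itemize}
\item[$(**)$] Every effective divisor $R$ with $R\cdot H=L\cdot H$ is numerically equivalent to $L$.
\end{itemize}
To find it, let $H$ range over a closed ball in the ample cone. Only finitely many effective classes $R$ satisfy $R\cdot H\le L\cdot H$ for some such $H$. Take a rational class in the ball outside the corresponding hyperplanes $(R-L)^\perp$, $R\not\equiv L$, and clear denominators.

Put $\delta=L\cdot H>0$. Let $e>4\delta^2$ be a large integer, let $C$ be a general member of $|eH|$, and put $d=e\delta$. The curve $C$ is smooth and connected, of genus at least two. We take for $U$ the image of the residue map
\[
H^0(\Sigma,K_\Sigma+C)\to H^0(C,K_C).
\]

We may assume that the linear systems used to cut out $\Sigma$ and $C$ separate subschemes of length at most $2n+2$. Containing a given $\zeta$ then imposes $\ell$ conditions on each of the $\nu-1$ hypersurfaces. By Lemma \ref{count}, there is no bad contact with $\zeta\subset C$. A contact with $\kappa\ge n+1$ contains one with $\kappa=n+1$, which is necessarily bad. We conclude that no $H_x$ contains $C$, and that \eqref{derivative} is surjective for every contact with $\zeta\subset C$.

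\subsection{Proof of Theorem \ref{abel}(a)}
The divisors $D_x=H_x\cap C$ define a morphism $X\to\mathrm{Sym}^dC$. Its composition with the Abel--Jacobi map is a translate of the map $X\subset A\to\Pic^0(C)$. Here $A\to\Pic^0(C)$ is injective, since $H_1(C,\ZZ)\to H_1(\Sigma,\ZZ)$ is surjective. Thus $X$ is embedded in $\mathrm{Sym}^dC$. We define $V$ to be its preimage in $C^d$. It is invariant under the symmetric group $\mathfrak S_d$, with quotient $X$.

Write $D_x=\sum m_it_i$, and let $z_i$ be a coordinate on $C$ centred at $t_i$. The tangent space of $\mathrm{Sym}^dC$ at $D_x$ is $\bigoplus\CC[z_i]/(z_i^{m_i})$. At a point over $D_x$, the image of the differential of $C^d\to\mathrm{Sym}^dC$ is spanned by the elements $z_i^{m_i-1}$. The map from $T_xX$ to the cokernel of this differential is therefore \eqref{derivative} for $\zeta=\sum_{m_i\ge2}m_it_i$, and so it is surjective. This means that $C^d\to\mathrm{Sym}^dC$ is transverse to $X$. Hence $V$ is smooth.

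To prove that $V$ is connected, let $V_0$ be a component and $G_0\subset\mathfrak S_d$ its stabilizer. The space $V/\mathfrak S_{d-1}$ is
\[
I=\{(x,[s])\in X\times C: s(x)=0\}.
\]
Its fibres over $C$ are ample divisors of $X$, which are connected because $n\ge2$. Hence $I$ is connected, and $G_0$ is transitive on $\{1,\dots,d\}$. The stabilizers of the points of $V_0$ generate a normal subgroup $G_1$ of $G_0$, and $G_1$ is generated by transpositions. The action of $G_0/G_1$ on the set of orbits of $G_1$ in $\{1,\dots,d\}$ defines a connected unramified cover $X'\to X$ through which $I\to X$ factors. This cover thus has a section over an ample divisor. The preimage of that divisor is ample, hence connected, so $X'=X$. It follows that $G_1$ is transitive. A transitive group generated by transpositions is $\mathfrak S_d$, and therefore $V=V_0$.

\subsection{Proof of Theorem \ref{abel}(b)}
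The space $U$ is the kernel of the map $H^0(C,K_C)\to H^1(\Sigma,K_\Sigma)$. By Serre duality it is the annihilator of the tangent space of $A$ in $\Pic^0(C)$. The classes of the divisors $D_x$ lie in a translate of $A$, so \eqref{relation} holds for every map to $V$.

For the converse we use the vector bundle method of Reider \cite{Reider}; compare Serrano's extension theorem for pencils \cite{Serrano}. Assume \eqref{relation}. At a general point $y\in M$ the points $q_i(y)$ are distinct, and there is a tangent vector on which no $dq_i$ vanishes. Put $D=\sum q_i(y)$. Evaluating \eqref{relation} on this vector shows that a section of $K_\Sigma+C$ which vanishes at $d-1$ points of $D$ vanishes at the remaining one. By \cite{GH} there is then a rank two vector bundle $\mathcal V$ on $\Sigma$ with an exact sequence
\[
0\to\OO_\Sigma\to\mathcal V\to\mathcal I_D(C)\to0 .
\]
It has $c_1^2-4c_2=e^2H^2-4e\delta>0$. Bogomolov's instability theorem \cite{Bogomolov} gives an exact sequence
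\[
0\to\OO_\Sigma(C-R)\to\mathcal V\to\mathcal I(R)\to0,\qquad (C-2R)\cdot H>0,
\]
where $\mathcal I$ is the ideal of a finite subscheme. Comparing second Chern classes, we get $R\cdot(C-R)\le d$. Since $(C-R)\cdot H>0$, the induced map $\OO_\Sigma(C-R)\to\mathcal I_D(C)$ is non-zero. We may therefore take $R$ to be an effective divisor which contains $D$.

Put $r=R\cdot H$, so that $0<r<eH^2/2$. By the Hodge index theorem,
\[
er-\frac{r^2}{H^2}\le R\cdot(C-R)\le e\delta .
\]
The left-hand side exceeds $er/2$, so $r<2\delta$. Then $e(r-\delta)<4\delta^2<e$, whence $r\le\delta$. The divisor $R$ does not contain $C$, because $r<C\cdot H$. Thus $R\cap C$ is a divisor of degree $er\le d$ which contains $D$. This forces $r=\delta$ and $D=R\cap C$. By $(**)$ and $(*)$, we have $D=D_x$ for some $x\in X$.

So $(q_1,\dots,q_d)$ maps a dense subset of $M$ into the closed set $V$. This completes the proof of Theorem \ref{abel}.

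\section{Belyi maps in general position}\label{s4}

Let $C$ be a smooth projective curve over $\Qb$. A {\it Belyi map} is a non-constant morphism $C\to\PP^1$ over $\Qb$ which is unramified outside $\{0,1,\infty\}$. Its {\it cusps} are the points over these three values. We call it {\it primitive} if it is unramified at some point over $0$ and at some point over $1$. We write $\hgt$ for the absolute logarithmic height on $\PP^1(\Qb)$.

The polynomial $\vartheta(t)=t^2(3-2t)$ fixes its critical points $0,1,\infty$. Moreover $\vartheta(3/2)=0$ and $\vartheta(-1/2)=1$. Hence $\vartheta(x^N)$ is a primitive Belyi map for every Belyi map $x$ and every $N\ge1$.

\begin{lemm}\label{belyi}
For every finite set $E\subset C(\Qb)$ there is a primitive Belyi map whose values on $E$ have positive height. In particular, no point of $E$ is a cusp.
\end{lemm}

\begin{proof}
By Mochizuki's theorem \cite{Mochizuki} there is a Belyi map $x$ with no cusp in $E$. Take $\vartheta(x^N)$, where $N$ is large and congruent to $1$ modulo the orders of the roots of unity in $x(E)$. If $a\in x(E)$ is a root of unity, then $a\neq1$ and $|\vartheta(a^N)|=|3-2a|>1$. Otherwise $\hgt\vartheta(a^N)=3N\hgt(a)+O(1)$ tends to infinity.
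\end{proof}

Let $\beta_1,\beta_2$ be primitive Belyi maps on $C$, and let $m\ge6$ be a common multiple of their ramification indices. Let $Z_i\to C$ be the cover obtained by extracting $m$-th roots of $\beta_i$ and $1-\beta_i$. It is branched only over cusps of $\beta_i$. Since $\beta_i$ is primitive, its Galois group is $(\ZZ/m)^2$ and is {\it generated by the stabilizers of points of $Z_i$}. The two roots define a map $Z_i\to Q_m$, which is unramified by Abhyankar's lemma. We put
\[
S(\beta_1,\beta_2)=(Z_1\times Z_2)\times_{Q_m\times Q_m}S_m .
\]
This surface is defined over $\Qb$ and may be disconnected. It is an unramified cover of $S_m$, so Proposition \ref{siu} applies to each of its components. It is also a Galois cover of $Z_1\times Z_2$, and it has a finite map
\[
\Psi:S(\beta_1,\beta_2)\to C\times C .
\]

Belyi maps have no continuous parameters, so Bertini's theorem cannot put $\Psi$ in general position. We use heights instead. Buonerba \cite{Buonerba} also uses a comparison of heights to avoid unwanted ramification of Belyi maps.

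\begin{prop}\label{transverse}
Let $W$ be a smooth projective variety, possibly disconnected, and $\Phi=(p,p'):W\to C\times C$ a morphism, both defined over $\Qb$. There are primitive Belyi maps $\beta_1,\beta_2$ for which $\Psi$ is transverse to $\Phi$.
\end{prop}

\begin{proof}
Call a cotangent line at a point $t=(t_1,t_2)$ of $C\times C$ {\it critical} for a map if it pulls back to zero at some point over $t$. We have to arrange that no line is critical for both $\Phi$ and $\Psi$.

The curve $R_m$ lies over the diagonal of $\PP^1\times\PP^1$. Its preimage in $Z_1\times Z_2$ therefore lies over the curve
\[
\Theta=\{t\in C\times C:\beta_1(t_1)=\beta_2(t_2)\}.
\]
At a point of $\Theta$ either both coordinates are cusps or neither is. In the second case we call the point {\it ordinary}. There $\Theta$ is smooth and unramified over both factors. Every critical line of $\Psi$ is thus of one of the following kinds:
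\begin{itemize}
\item[(i)] the line $[dt_1]$ at a point where $t_1$ is a cusp of $\beta_1$;
\item[(ii)] the line $[dt_2]$ at a point where $t_2$ is a cusp of $\beta_2$;
\item[(iii)] any line at a point where both coordinates are cusps;
\item[(iv)] the conormal line of $\Theta$ at an ordinary point.
\end{itemize}

The critical lines of $\Phi$ form a closed subset $\Lambda$ of the projectivized cotangent bundle, defined over $\Qb$. By generic smoothness, a general point of an irreducible component of $\Lambda$ annihilates the tangent space of the image of that component in $C\times C$. Hence each component either lies over a point or is the closure of the set of conormal lines of an irreducible curve.

Choose $\beta_2$ so that none of its cusps is a critical value of $p'$. This excludes (ii), and the fibres of $p'$ over these cusps are smooth. Let $E\subset C(\Qb)$ be the finite set formed by the critical values of $p$, the critical values of the restrictions of $p$ to these fibres, and the first coordinates of the points over which a whole component of $\Lambda$ lies. Let $x$ be the Belyi map given by Lemma \ref{belyi} for $E$, and put
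\[
\beta_1=\vartheta(x^N).
\]
As $N\to\infty$, the heights of the values of $\beta_1$ on $E$ tend to infinity. So for large $N$ no point of $E$ is a cusp, which excludes (i) and (iii). For the same reason, $\Theta$ avoids the points over which a whole component of $\Lambda$ lies. The conormal lines of horizontal and vertical curves are not of kind (iv).

It remains to consider a component $\Lambda_0$ of $\Lambda$ on which neither $t_1$ nor $t_2$ is constant. Let $\Lambda_1$ be the normalization of the possibly reducible curve
\[
\{(\lambda,w)\in\Lambda_0\times\PP^1:\vartheta(w)=\beta_2(t_2(\lambda))\}.
\]
It does not depend on $N$. The functions $x=x(t_1)$ and $w$ are non-constant on each of its components. Consider on it the rational function
\[
\tau=\frac{d\log w}{d\log x}.
\]
Suppose that $\lambda\in\Lambda_0$ is of kind (iv). It lifts to a point $y\in\Lambda_1$ with $w(y)=x(y)^N$. Near the image of $y$ in $C\times C$, the functions $x$ and $w$ are non-vanishing local coordinates and $\Theta$ has equation $w=x^N$. The points of $\Lambda_1$ near $y$ correspond to the lines $[\tau\,d\log x-d\log w]$. Consequently
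\begin{equation}\label{tangency}
w(y)=x(y)^N\qquad\text{and}\qquad\tau(y)=N .
\end{equation}
For large $N$, the point $y$ cannot lie on a component where $\tau$ is constant, so it is algebraic. Since $x$ is non-constant on every component, the comparison of heights on a curve gives a constant $c$, independent of $N$, such that
\[
\hgt w\le c(\hgt x+1)\qquad\text{and}\qquad\hgt\tau\le c(\hgt x+1)
\]
on $\Lambda_1(\Qb)$. If $N\ge2c$, the first equation in \eqref{tangency} gives $\hgt x(y)\le1$. The second then gives $\log N\le2c$. So for large $N$ there is no such $\lambda$.
\end{proof}

\section{Proof of Theorems \ref{criterion} and \ref{cover}}\label{s5}

\subsection{Proof of Theorem \ref{cover}}
Apply Theorem \ref{abel} with $k=\Qb$, and let $p_1,\dots,p_d:V\to C$ be the coordinates. Since $\dim V\ge2$, some pair $(p_i,p_j)$ maps $V$ onto $C\times C$. By symmetry, every pair with $i\neq j$ does. We keep the name $p_i$ for the induced maps on covers of $V$.

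Put $W_1=V$. For $j=2,\dots,d$ in turn, apply Proposition \ref{transverse} to the map $(p_1,p_j):W_{j-1}\to C\times C$, call the resulting surface $S^{(j)}$, and put
\[
W_j=W_{j-1}\times_{C\times C}S^{(j)} .
\]
Each $W_j$ is smooth of pure dimension $n$, finite over $V$ and defined over $\Qb$. A point of $W=W_d$ consists of a point $v\in V$ and, for each $j$, a point of $S^{(j)}$ over $(p_1(v),p_j(v))$.

We claim that {\it all connected components of $W$ are isomorphic over $V$.} The product of the Galois groups of the covers $S^{(j)}\to Z_1^{(j)}\times Z_2^{(j)}$ acts on $W$ over $V$, so it suffices to show that the quotient is connected. This quotient is obtained from $V$ by successive base changes along the covers $Z_i^{(j)}\to C$. Let $Z\to C$ be one of these covers, with group $K$, and let $V'$ be a connected projective algebraic set which maps onto $C$. The group $K$ permutes the connected components of $V'\times_CZ$ transitively. Each of them maps onto $V'$, hence onto $C$, hence onto $Z$. It therefore contains a fixed point of the stabilizer of any given point of $Z$, and so it is invariant under that stabilizer. The stabilizers generate $K$, so $V'\times_CZ$ is connected. The claim follows by induction.

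Let $Y$ be a connected component of $W$. It is a smooth finite cover of $V$, and hence of $X$. For each $j$ it maps onto a component of $S^{(j)}$.

\medskip
{\it Proof of} (a). By Poincar\'e duality on $Y$, the map $h^*$ is injective on $H^*(Y,\RR)$. A surjective morphism of projective manifolds is also injective on real cohomology. Proposition \ref{siu} therefore shows that each composition $M\to Y\to S^{(j)}$ is homotopic to a holomorphic or antiholomorphic map $g_j$.

The first coordinates $M\to C$ of the maps $g_j$ are all homotopic to $p_1\circ h$, which is injective on cohomology. The pull-back of a non-zero holomorphic $1$-form cannot have both Hodge types $(1,0)$ and $(0,1)$. Hence the $g_j$ are all holomorphic or all antiholomorphic. After replacing $M$ by $\overline M$ if necessary, they are all holomorphic. By the uniqueness principle of Section \ref{s2}, they have the same first coordinate $q_1$. For $j\ge2$, let $q_j$ be the second coordinate of $g_j$.

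Each $q_i$ is homotopic to $p_i\circ h$. For $i\neq j$ the map $(q_i,q_j)$ is thus non-zero on $H^4(C\times C,\RR)$, so the $q_i$ are non-constant and pairwise distinct. For $\omega\in U$, the holomorphic form $\sum q_i^*\omega$ represents the class $h^*[\sum p_i^*\omega]=0$. Since $M$ is K\"ahler, this form vanishes. By Theorem \ref{abel}(b), the map $q=(q_1,\dots,q_d)$ takes its values in $V$.

We have obtained a holomorphic map $(q,g_2,\dots,g_d)$ from $M$ to a component of $W$. By the claim, it yields a holomorphic map $g:M\to Y$ which lifts $q$. Let $\eta$ be the pull-back to $Y$ of an ample class of $C^d$. Then $g^*\eta=h^*\eta$, and $\eta^n$ generates $H^{2n}(Y,\RR)$ because $Y\to C^d$ is finite. Hence $g^*=h^*\ne0$ on $H^{2n}(Y,\RR)$. In particular $g$ is surjective.

\medskip
{\it Proof of} (b). Let $M$ be a compact K\"ahler manifold and $h:M\to Y$ a homotopy equivalence. Then $\dim M=n$. After conjugating $M$ if necessary, (a) gives a holomorphic map $g:M\to Y$ of degree one. The map $g^*$ is injective on $H^2(Y,\RR)$, and hence bijective because $b_2(M)=b_2(Y)$. A K\"ahler class of $M$ is therefore pulled back from $Y$, so $g$ has no fibre of positive dimension. A finite map of degree one onto a manifold is an isomorphism. This proves Theorem \ref{cover}.

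\subsection{Proof of Theorem \ref{criterion}}
If $X$ is arithmetic, Theorem \ref{cover} provides the cover. Conversely, let $Y\to X$ be a finite cover with $Y$ strongly rigid. Then $Y$ is projective, so it is a fibre of a smooth projective family, defined over $\Qb$, over an irreducible base. A fibre over a $\Qb$-point is diffeomorphic to $Y$, and hence isomorphic to $Y$ or to $\overline Y$. In both cases $Y$ is arithmetic.

It follows that $Y$ is a finite cover of $X^\sigma$ for every automorphism $\sigma$ of $\CC$ which fixes $\Qb$. By the theorem of Maehara \cite{Maehara} and Hacon--McKernan \cite{HM}, only finitely many subfields of $\CC(Y)$ are function fields of varieties of general type. If two finite covers $Y\to X'$ and $Y\to X''$ of smooth varieties define the same subfield, then the image of $Y$ in $X'\times X''$ is finite and birational over both factors, so $X'\cong X''$. The varieties $X^\sigma$ thus fall into finitely many isomorphism classes. By \cite[Crit. 2.1]{GD1}, $X$ is arithmetic.

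\begin{rema}
There is also a criterion in arbitrary Kodaira dimension. The cover constructed at the beginning of \S\ref{divisors} is Galois and of general type. Moreover, the automorphisms of an arithmetic variety of general type are finite in number, and so are defined over $\Qb$. Hence a smooth projective variety of dimension at least two is arithmetic if and only if it is the quotient, by a finite group, of a smooth variety of general type which has a strongly rigid finite cover.
\end{rema}

\end{document}
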